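\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Bg}{Big}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[A compactness criterion for Calabi--Yau manifolds]{The volume of a divisor and a Mahler compactness criterion for Calabi--Yau manifolds}
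\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a Calabi--Yau manifold of any dimension, a set of real ample classes of volume one is relatively compact modulo automorphisms if and only if its Seshadri constants are bounded away from zero. For threefolds we obtain the corresponding criterion for the birational automorphism group acting on big movable classes. These results establish the thick part of the Kawamata--Morrison cone conjecture, and produce automorphisms from numerical information alone. They also determine the order of magnitude of the volume function on the thick part. The proof iterates Wronskians and uses a height inequality to rule out the collapse of Ricci-flat metrics.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The volume function and the cone conjecture}

\subsubsection{Conventions}
A \emph{Calabi--Yau manifold} is a smooth complex projective variety $X$ of dimension $n\geq 3$ with $K_X\cong\cO_X$ and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. Thus $N^1(X)_\R=H^2(X,\R)$, and we denote its dimension by $\rho$. We write $\Amp(X)$, $\Bg(X)$ and $\Mov(X)$ for the ample, big and closed movable cones, and $\alpha\leq\beta$ if $\beta-\alpha$ is pseudoeffective. Minimal models of $X$ are isomorphic to $X$ in codimension one, and we identify their N\'eron--Severi spaces with that of $X$. The group $\Bir(X)$ acts on this space, preserving the lattice and the volume function.

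\subsubsection{Recurrence}
Let $D$ be on the boundary of the pseudoeffective cone and let $A$ be ample. For Wehler manifolds, Filip, Lesieutre and Tosatti \cite{FLT} computed the decay of $\vol(D+sA)$ by following the path $D+sA$ in the quotient of the projectivized big cone by $\Bir(X)$. The answer depends on when the path returns to a compact set. Their analysis, like those of \cite{Les,HS,JW}, begins with a large group of birational automorphisms that is known to exist; for Wehler manifolds it comes from \cite{CO}.

\subsubsection{The cone conjecture}
On a general Calabi--Yau manifold, such a group is only predicted. The conjecture of Morrison and Kawamata \cite{Mor,Kaw} says that $\Aut(X)$ and $\Bir(X)$ have rational polyhedral fundamental domains on the effective nef and movable cones. For K3 surfaces the necessary automorphisms come from the Torelli theorem, for which there is no substitute here.

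What is known in general concerns \emph{integral} classes: ample line bundles of bounded volume fall into finitely many $\Aut(X)$-orbits. This is due to Szendr\H{o}i \cite{Sze} for threefolds and to Serebrennikov \cite{Ser} in all dimensions. It says nothing about a region of the cone that contains no line bundle of small volume, and there was no reason for such line bundles to exist. We show that they do, wherever local positivity allows it.

\subsection{The main result}
The Seshadri constant of a nef class $\alpha$ on a smooth projective variety is
\[
\ve(\alpha)=\inf_{x\in C}\frac{\alpha\cdot C}{\mult_xC},
\]
where the infimum is over all points $x$ and all curves $C$ through $x$. It will play the role that the length of the shortest vector plays in Mahler's criterion for lattices.

\begin{theorem}[Compactness criterion]\label{main}
Let $X$ be a Calabi--Yau manifold and let $\mathcal S$ be a set of real ample classes with $\alpha^n=1$. The following are equivalent.
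\begin{enumerate}
\item[(i)] $\mathcal S\subset\Aut(X)\cdot\mathcal K$ for a compact set $\mathcal K\subset\Amp(X)$.
\item[(ii)] $\inf_{\alpha\in\mathcal S}\ve(\alpha)>0$.
\item[(iii)] The Ricci-flat K\"ahler metrics in the classes $\alpha\in\mathcal S$ have uniformly bounded curvature and diameter.
\end{enumerate}
\end{theorem}

The substance is that (ii) implies (i). For instance, if one sequence of ample classes of volume one leaves every compact set while its Seshadri constants stay bounded below, then $\Aut(X)$ is infinite.

\subsection{The birational version}
The Seshadri constant vanishes on every wall between two nef cones, so we replace it by a birational invariant. Let $Y$ be a smooth projective variety and $f\colon Y\dashrightarrow X$ a birational map. Since $K_X$ is trivial, $f$ is a birational contraction. For $\alpha\in\Bg(X)$ set
\[
\hat\ve(\alpha)=\sup\{\ve(\beta)\ :\ f\colon Y\dashrightarrow X\text{ as above},\ \beta\in\Amp(Y),\ f_*\beta\leq\alpha\}.
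\]
We have $0<\hat\ve\leq\vol^{1/n}$, and $\hat\ve$ is $\Bir(X)$-invariant. It is monotone and homogeneous of degree one, hence continuous on $\Bg(X)$.

\begin{theorem}[Birational compactness criterion]\label{bir}
Let $X$ be a Calabi--Yau manifold and $\delta>0$. There is a compact set $\mathcal K\subset\Bg(X)$ such that $\Bir(X)\cdot\mathcal K$ contains every class $\alpha$ that is nef on some smooth minimal model of $X$ and has $\vol(\alpha)=1$ and $\hat\ve(\alpha)\geq\delta$.

In particular, if $n=3$, a set of classes of volume one in $\Mov(X)$ is relatively compact in $\Bg(X)/\Bir(X)$ if and only if $\hat\ve$ is bounded away from zero on it.
\end{theorem}

\begin{corollary}[Finiteness of thick minimal models]\label{models}
For each $\delta>0$, up to isomorphism only finitely many smooth minimal models of $X$ carry a real ample class $\alpha$ with $\ve(\alpha)^n\geq\delta\,\alpha^n$.
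\end{corollary}

The finiteness theorems of \cite{Sze,Ser} assume a polarization of bounded degree. Here no degree is bounded in advance.

\subsection{Consequences for the volume}
Let $\lambda(\alpha)$ be the Lebesgue measure of $\{\xi:0\leq\xi\leq\alpha\}$. It depends only on the shape of the pseudoeffective cone.

\begin{corollary}[Volume on the thick part]\label{volume}
For each $\delta>0$ there is $C$ such that
\[
C^{-1}\lambda(\alpha)^{n/\rho}\leq\vol(\alpha)\leq C\lambda(\alpha)^{n/\rho}
\]
for all big $\alpha$ that are nef on a smooth minimal model and satisfy $\hat\ve(\alpha)^n\geq\delta\vol(\alpha)$.
\end{corollary}

In Picard number two, the movable cone conjecture is known once $\Bir(X)$ is infinite \cite{LP}. We can now deduce that hypothesis from the behavior of a single ray.

\begin{corollary}[Picard number two]\label{two}
Suppose $\rho=2$, let $A$ be ample, and let $D\neq0$ be on the boundary of the pseudoeffective cone. Assume that $D$ is nef, or that $n=3$ and $D\in\Mov(X)$. Then $\Bir(X)$ has infinite image in $\mathrm{GL}(N^1(X))$ if and only if
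\begin{equation}\label{rec}
\limsup_{s\downarrow0}\frac{\hat\ve(D+sA)^n}{\vol(D+sA)}>0.
\end{equation}
In that case $C^{-1}s^{n/2}\leq\vol(D+sA)\leq Cs^{n/2}$ for $0<s\leq1$.
\end{corollary}

\subsection{What remains open}
We do not prove the full cone conjecture. Our results settle the region where the normalized Seshadri constant is bounded below, for every value of the bound. The ends of the quotient, where it tends to zero, are not described here. The first question about them is whether special points matter.

\begin{question}
Does Theorem \ref{bir} remain true if $\hat\ve(\alpha)$ is replaced by the Seshadri constant of $\alpha$ at a very general point?
\end{question}

\subsection{Idea of proof}

\subsubsection*{Collapsing}
The main step is to bound the diameter of a Ricci-flat metric. The Seshadri constant alone cannot do this, since the diameter can tend to infinity in a polarized degeneration \cite{LT}. We must use that $X$ is fixed, and we do so through its field of definition.

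\subsubsection*{Wronskians and heights}
Since $K_X$ is trivial, a Wronskian of sections of a line bundle is a section of a power of that bundle. In Section \ref{sec:wr} we show that Wronskians are very small when the diameter is large. The argument uses the Pl\"ucker formulas for osculating maps, as in Ahlfors' theory of associated curves. On the other hand, Wronskians preserve integrality. The Seshadri bound lets us repeat the operation indefinitely, which in Section \ref{sec:ht} contradicts a Liouville inequality unless some conjugate of $X$ has bounded diameter. The model for this step is Masser's matrix lemma for abelian varieties and its treatment by Bost \cite{Mas,Bos}.

\subsubsection*{Line bundles}
With the diameter bounded, we pass to a Gromov--Hausdorff limit. It is a complex space by a recent theorem of Dai and Liu \cite{DL}, which removes the polarization from the work of Donaldson and Sun \cite{DS}. In Section \ref{sec:gh} we show that the limit carries a K\"ahler cocycle. A rational approximation of it gives a line bundle comparable to $\alpha$. Section \ref{sec:aut} then applies the finiteness theorems of Birkar \cite{Bir} and Serebrennikov \cite{Ser}. The results we use from the preprints \cite{DL,Ser} are stated as Theorems \ref{DL} and \ref{Ser}.

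\section{Wronskians on Ricci-flat manifolds}\label{sec:wr}

\paragraph{Outline of section}
We prove that on a Ricci-flat manifold of large diameter, Wronskians of high order are exponentially small. This section is purely analytic.

\subsection{The estimate}

\subsubsection{Setup}
Let $\cL$ be a line bundle on a complex $n$-fold $X$. The bundle $J^m\cL$ of $m$-jets has rank $N_m=\binom{m+n}{n}$ and determinant $\cL^{N_m}\otimes K_X^{b_m}$, where $b_m=mN_m/(n+1)$. So $N=N_m$ sections of $\cL$ have a Wronskian
\begin{equation}\label{wr}
W(s_1,\dots,s_N)=\det\big(\partial^{[a]}s_j\big)_{|a|\leq m,\ j\leq N}\,(dz_1\wedge\dots\wedge dz_n)^{b_m},
\end{equation}
which is a section of $\cL^N\otimes K_X^{b_m}$. Here $\partial^{[a]}=\partial^a/a!$. The expression does not depend on the coordinates or on the trivialization of $\cL$.

\begin{theorem}[Wronskians and diameter]\label{small}
Given $n$ and $c\in(0,1]$, there is $C$ with the following property. Let $(X,\omega)$ be a compact Ricci-flat K\"ahler $n$-fold with $1\leq\int_X(\omega/2\pi)^n\leq2$ and diameter $d\geq C$. Let $\cL$ be a Hermitian line bundle with curvature $k\omega$, where $m=ck$ is a positive integer. Assume that all balls of radius at most $k^{-1/2}$ have at least half the Euclidean volume. Then, with $N=N_m$,
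\[
\log\sup_X|W(s_1,\dots,s_N)|^2\leq\sum_j\log\sup_X|s_j|^2-Nk\big(d^{\frac1{n+1}}-C\log d\big).
\]
\end{theorem}

\subsubsection{Standard estimates}
We may assume that $\sup|s_j|=1$ and $W\not\equiv0$. Let $V$ be the span of the $s_j$, and let $\mu$ be the volume measure scaled to have mass one. Fix $p\in X$ and write $B_r=B(p,r)$. In this section, constants depend only on $n$ and $c$.

Volume comparison and the linear volume growth estimate for nonnegative Ricci curvature give
\begin{equation}\label{balls}
\mu(B_1)\geq d^{-2n},\qquad\mu(B_4)\leq C/d.
\end{equation}
We also use the mean value inequality (see \cite{Li}): if $f\geq0$ and $\Delta f\geq-Cr^{-2}f$ on $B(x,r)$, then
\begin{equation}\label{mv}
f(x)\leq\frac{C'}{\mu(B(x,r))}\int_{B(x,r)}f\,d\mu.
\end{equation}
Give $V$ the inner product of $L^2(B_2,\mu)$, and let $G$ be the Gram matrix of $s_1,\dots,s_N$.

\subsection{Most sections are small on a ball}

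\begin{lemma}[The Gram determinant]\label{gram}
We have $\log\det G\leq-Nk\big(d^{\frac1{n+1}}-C\big)$.
\end{lemma}

\begin{proof}
Let $0\leq\chi\leq1$ be a Cheeger--Colding cutoff \cite{CC96}: it equals $1$ on $B_2$, is supported in $B_4$, and has $|\Delta\chi|\leq C$. For $\tau\geq0$, let $G_\tau$ be the Gram matrix for $\int_X|s|^2e^{k\tau\chi}d\mu$. Let $P_\tau$ be the sum of $|e|^2e^{k\tau\chi}$ over a basis $e$ of $V$ orthonormal for this norm.

For $s\in V$, the function $f=|s|^2e^{k\tau\chi}$ satisfies $\Delta f\geq-Ck(1+\tau)f$. Applying \eqref{mv} with $r^{-2}=k(1+\tau)$ gives $P_\tau\leq Ck^n(1+\tau)^n$. By \eqref{balls},
\[
\frac{\partial}{\partial\tau}\log\det G_\tau=k\int_X\chi P_\tau\,d\mu\leq\frac{Ck^{n+1}(1+\tau)^n}{d}.
\]
Hadamard's inequality gives $\det G_0\leq1$, and $G\leq e^{-k\tau}G_\tau$. Hence
\[
\log\det G\leq-Nk\tau+Ck^{n+1}(1+\tau)^{n+1}/d.
\]
Take $\tau=d^{1/(n+1)}$ and use $N\geq c^nk^n/n!$.
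\end{proof}

\subsection{A Cauchy inequality}
We need a Cauchy inequality for derivatives of order comparable to $k$, although we have no bound on the sectional curvature.

\subsubsection{Notation}
For $j\leq m$, let $\Phi_j$ be the sum of the squared norms of the Wronskians of order $j$ formed from the $N_j$-element subsets of an orthonormal basis of $V$. In particular
\begin{equation}\label{factor}
|W(s_1,\dots,s_N)|^2=\Phi_m\cdot\det G.
\end{equation}
Let $x$ be a point where $W\neq0$, and let $V_j\subset V$ be the sections vanishing to order at least $j$ at $x$. Choose coordinates and a frame of $\cL$ that are unitary at $x$. Taking leading terms identifies $V_j/V_{j+1}$ with the space $S_j$ of forms of degree $j$.

On $S_j$ we use the Fock inner product, for which the monomials are orthogonal and $|z^a|^2=a!$. Define $\gamma_j(x)$ so that $1/\gamma_j$ is the geometric mean of the eigenvalues of the quotient inner product of $V_j/V_{j+1}$ relative to the Fock one. Then $\gamma_0=\Phi_0$ and
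\begin{equation}\label{prod}
\Phi_m=\prod_{j\leq m}\gamma_j^{\dim S_j}\Big/\prod_{|a|\leq m}a!.
\end{equation}

\begin{lemma}[Pl\"ucker inequality]\label{pl}
For $j<m$ we have $\int_X(\gamma_{j+1}/\gamma_j)\,d\mu\leq Ck$.
\end{lemma}

\begin{proof}
Since $K_X$ is flat, $\theta=N_jk\omega+\sqrt{-1}\partial\bar\partial\log\Phi_j$ is a closed positive current, and its trace has total mass at most $CN_jk$ with respect to $\mu$. On $\{W\neq0\}$, it is the pullback of the Fubini--Study form under the map $x\mapsto V_{j+1}$ to the Grassmannian. Its trace there is the squared norm of the differential of this map.

The differential in a direction $\xi$ is a map $V_{j+1}\to V/V_{j+1}$. It kills $V_{j+2}$, takes values in $V_j/V_{j+1}$, and induces $-\partial_\xi\colon S_{j+1}\to S_j$. Choose Fock-orthonormal bases $e_p$ of $S_{j+1}$ and $e'_q$ of $S_j$ that diagonalize the quotient inner products, with eigenvalues $\lambda_p$ and $\lambda'_q$. Then
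\[
\operatorname{tr}_\omega\theta=\sum_{p,q}t_{pq}\frac{\lambda'_q}{\lambda_p},\qquad t_{pq}=\sum_l|\langle\partial_le_p,e'_q\rangle|^2.
\]
The Fock adjoint of $\partial_l$ is multiplication by $z_l$. Euler's identity therefore gives $\sum_qt_{pq}=j+1$ for every $p$, and $\sum_pt_{pq}=j+n$ for every $q$. The sum of all the $t_{pq}$ is $(j+1)\dim S_{j+1}=nN_j$. The weighted inequality between arithmetic and geometric means now gives $\operatorname{tr}_\omega\theta\geq nN_j\gamma_{j+1}/\gamma_j$, and we integrate.
\end{proof}

\subsubsection{Proof of Theorem \ref{small}}
Rewrite \eqref{prod} as
\[
\log\Phi_m=N\log\gamma_0+\sum_{j<m}(N-N_j)\log\frac{\gamma_{j+1}}{k\gamma_j}+\sum_{|a|\leq m}\log\frac{k^{|a|}}{a!}.
\]
On $B_1$ we have $\gamma_0\leq Ck^n$, by \eqref{mv} with $r=k^{-1/2}$. Also $k^{|a|}/a!\leq e^{nk}$. So on $B_1$ the function $u=(Nk)^{-1}\log\Phi_m$ satisfies
\[
u\leq C+\frac1k\sum_{j<m}\log\Big(1+\frac{\gamma_{j+1}}{k\gamma_j}\Big).
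\]
By Jensen's inequality, Lemma \ref{pl} and \eqref{balls}, the average of $u^+$ over $B_1$ is at most $C\log d$. Since $\Delta u\geq-C$, we can apply \eqref{mv} to $1+u^+$ and obtain $u(p)\leq C\log d$. Together with \eqref{factor} and Lemma \ref{gram}, this gives the desired bound at the arbitrary point $p$. \qed

\section{Heights and the diameter}\label{sec:ht}

\paragraph{Outline of section}
We attach a height to sections and bound it from below. We then show that if every conjugate of our manifold had large diameter, repeated Wronskians would violate the bound.

\subsection{Statement}
Fix a Calabi--Yau manifold $X$ and a holomorphic volume form $\Omega$, both defined over a finitely generated field $K\subset\C$. Let $\bar K\subset\C$ be its algebraic closure. Since $H^1(X,\cO_X)=0$, every line bundle on $X$ is defined over $\bar K$. So is every minimal model $X'$, because it is the ample model of a line bundle. For an embedding $\sigma\colon\bar K\to\C$, write $X'_\sigma$ for the resulting complex variety. It has the same N\'eron--Severi lattice, cones and volume function as $X'$.

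\begin{theorem}[Some conjugate does not collapse]\label{diam}
For each rational $c\in(0,1]$ there is $d_0=d_0(X,c)$ with the following property. Let $X'$ be a smooth minimal model of $X$, and let $\alpha$ be a rational ample class on $X'$ with $1\leq\alpha^n\leq2$ and $\hat\ve(\alpha)>c$. Then for some $\sigma$, the Ricci-flat metric on $X'_\sigma$ in the class $2\pi\alpha$ has diameter at most $d_0$.
\end{theorem}

It is essential that $d_0$ does not depend on $X'$ or $\alpha$. The constants $C_1,C_2,C_3$ below depend only on $X$ and on choices made once and for all.

\subsection{Non-archimedean estimates}

\subsubsection{Setup}
Choose transcendence bases $u=(u_1,\dots,u_t)$ of $K/\Q$ and $x=(x_1,\dots,x_n)$ of $K(X)/K$. We allow $t=0$. Put $F=\bar K(X)$.

Each prime element of the factorial ring $\Z[u]$ defines an absolute value $v$ on $\Q(u)$, which we call finite. We use one more non-archimedean absolute value, $|P|_\infty=e^{\deg P}$. Extend each of these to $\Q(u,x)$ by the Gauss norm in $x$. For $f\in F$, let $\|f\|_v$ be the maximum of $|f|_w$ over all extensions $w$ of $v$ to $F$. Set
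\[
\mathcal R=\{f\in F:\|f\|_v\leq1\text{ for all finite }v\},\qquad\deg f=\log\|f\|_\infty.
\]
Then $\mathcal R$ is a ring, and every $f\in F$ has a nonzero $\Z[u]$-multiple in $\mathcal R$.

For $f_1,\dots,f_N\in F$ with $N=N_m$, define
\[
W_\Omega(f_1,\dots,f_N)=W(f_1,\dots,f_N)/\Omega^{b_m}\in F.
\]

\begin{lemma}[Wronskians are integral]\label{int}
After multiplying $\Omega$ by a fixed element of $\Q(u)^*$, the following holds for all $m$. If $f_1,\dots,f_N\in\mathcal R$, then $W_\Omega(f_1,\dots,f_N)$ lies in $\mathcal R$ and has degree at most $\sum\deg f_j+C_1b_m$.
\end{lemma}

\begin{proof}
Write $K(X)=\Q(u,x)(y)$, where $y$ has monic minimal polynomial over $\Z[u,x]$. Let $q\in\Z[u]$ be the square of the content of its discriminant. Consider the Taylor homomorphism
\[
F\to F[[z]],\qquad f\mapsto\sum_a(\partial_x^{[a]}f)\,z^a,
\]
and fix an extension $w$ of $v$ to $F$. By Hensel's lemma, the series of $y$ converges on every closed polydisc of radius $r<r_v$. Here $r_v=|q|_v$ for finite $v$, and $r_\infty\in(0,1]$ can be chosen independently of $w$.

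The restriction of $w$ to $\bar K(x)$ is a Gauss norm. Since $r<1$, a nonzero $P\in\bar K[x]$ is therefore sent to a unit of the Tate algebra of the polydisc, of norm $|P|_w$. So all of $F=\bar K(x)[y]$ is sent into the Tate algebra. The norm of this algebra is multiplicative, and it pulls back to an absolute value on $F$ extending $v$. Letting $r\to r_v$, we obtain
\[
\|\partial_x^{[a]}f\|_v\leq r_v^{-|a|}\|f\|_v.
\]
Write $dx_1\wedge\dots\wedge dx_n=h\,\Omega$, and rescale $\Omega$ so that $h/q^n\in\mathcal R$. The lemma follows from \eqref{wr} and the identity $\sum_{|a|\leq m}|a|=nb_m$.
\end{proof}

\subsection{The height of a section}

\subsubsection{Fixed choices}
Spread out $(X,\Omega)$ to a smooth family over a finite \'etale cover of a Zariski open subset of $\C^t$. Fix a closed ball $\mathcal B$ in that subset. Then $\int_{X_\sigma}|\Omega_\sigma|^2$ is bounded below for all $\sigma$ with $\sigma(u)\in\mathcal B$. This integral is a birational invariant. Also fix a closed ball $\mathcal B'\subset\C^n$.

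There is $C_2>0$ such that
\begin{equation}\label{remez}
\sup_E|P|\geq e^{-C_2\deg P}
\end{equation}
for every nonzero $P\in\Z[u,x]$ and every $E\subset\mathcal B\times\mathcal B'$ of at least half the measure. For $E=\mathcal B\times\mathcal B'$, this is Cauchy's inequality for a coefficient of top degree. The general case then follows from the Remez inequality \cite{BG}.

\subsubsection{Choices depending on $\alpha$}\label{choices}
Let $X'$ and $\alpha$ be as in Theorem \ref{diam}. Since $\hat\ve(\alpha)>c$, there are a birational map $f\colon Y\dashrightarrow X'$ from a smooth projective variety, an ample $\Q$-divisor $B$ on $Y$ with $\ve(B)>c$, and a $\Q$-divisor $L$ in the class $\alpha$ such that $L-f_*B$ is effective.

Some multiple $k_0B$ separates $ck_0$-jets at every point of $Y$ \cite[\S5.1]{Laz}. Then $kB$ separates $ck$-jets everywhere for every multiple $k$ of $k_0$. By spreading out and specializing, we may assume that $Y,f,B,L$ have these properties of ampleness, effectivity and jet separation and are defined, along with $X'$, over a finite extension $K'$ of $K$. All spaces of sections below are taken over $K'$ and regarded as subspaces of $F$.

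Spread out $(X',L)$ as before. Choose a compact set $\mathcal B_0\subset\mathcal B$, of at least three quarters of the measure, over which the family is smooth and $L$ is ample. Over $\mathcal B_0$, Yau's theorem \cite{Yau} gives a compact family of Ricci-flat metrics $\omega_\sigma\in2\pi\alpha$. Choose Hermitian metrics on $L$ with curvature $\omega_\sigma$ that vary continuously in this family.

For $s\in H^0(X',kL)$, let $\|s\|$ be the supremum of its pointwise norms on all $X'_\sigma$ with $\sigma(u)\in\mathcal B_0$. Call $s$ \emph{admissible} if $s\neq0$, $s\in\mathcal R$ and $\|s\|<\infty$. In that case set
\[
\hgt(s)=\log\|s\|+C_2\deg s.
\]
Every nonzero section has an admissible $\Z[u]$-multiple. Products of admissible sections are admissible, and $\hgt(ss')\leq\hgt(s)+\hgt(s')$.

\begin{lemma}[Liouville inequality]\label{liou}
There is $C_L$, depending on the choices in \ref{choices}, such that $\hgt(s)\geq-C_Lk$ for all $k>0$ and all admissible $s\in H^0(X',kL)$.
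\end{lemma}

\begin{proof}
Let $e=[K'(X):\Q(u,x)]$, and let $\mathrm{Nm}$ be the norm of this extension. The poles of $s$ are bounded by $k$ times a fixed divisor. So there is a fixed nonzero $g\in\Z[u,x]$ such that $P=g^k\,\mathrm{Nm}(s)$ lies in $\Q(u)[x]$ and has degree $O(k)$ in $x$. Since $s\in\mathcal R$, we have $P\in\Z[u,x]$. Its total degree is at most $e\deg s+O(k)$.

Remove from $\mathcal B_0\times\mathcal B'$ a small neighborhood of a suitable hypersurface, as well as the null set where the $u_i$ are algebraically dependent. This leaves a set $E$ of at least half the measure of $\mathcal B\times\mathcal B'$, independent of $s$ and $k$, with two properties. Over $E$, the value of $\mathrm{Nm}(s)$ is a product of $e$ values of $s$. At the corresponding points, the norm of the rational section $1$ of $kL$ is at least $e^{-O(k)}$. Thus $\log\sup_E|P|\leq e\log\|s\|+O(k)$. By \eqref{remez}, we get $e\cdot\hgt(s)\geq-O(k)$.
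\end{proof}

\subsection{Proof of Theorem \ref{diam}}

\subsubsection{One Wronskian}
Suppose that all the metrics $\omega_\sigma$ have diameter greater than $d_0$. They form a compact family, so the hypothesis on small balls in Theorem \ref{small} holds for all of them once $k$ is large. The pointwise norm of $\Omega_\sigma$ is constant, and it is bounded below in terms of $X$ alone.

Let $k$ be large and divisible, and put $m=ck$ and $N=N_m$, so that $b_m\leq Nk$. Take admissible $s_1,\dots,s_N\in H^0(X',kL)$ whose Wronskian $W_\Omega\in H^0(X',NkL)$ is nonzero. By Theorem \ref{small} and Lemma \ref{int}, it is admissible, and
\[
\hgt(W_\Omega)\leq\sum_j\hgt(s_j)-Nk\big(\tfrac12d_0^{\frac1{n+1}}-C\log d_0-C_3\big)
\]
for $d_0$ large, where $C=C(n,c)$. We can therefore fix $d_0=d_0(X,c)$ so that
\begin{equation}\label{gain}
\hgt(W_\Omega)\leq\sum_j\hgt(s_j)-2Nk.
\end{equation}

\subsubsection{Iteration}
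Let $\mathcal F_\ell(k)\subset H^0(X',kL)$ be the span of the admissible sections of height at most $\ell k$. Say that $\ell\in\R$ is \emph{attained} if
\begin{equation}\label{att}
H^0(Y,kB)\subset\mathcal F_\ell(k)\qquad\text{for all sufficiently large and divisible }k.
\end{equation}
Some $\ell$ is attained, because the section ring of $B$ is finitely generated. We claim that if $\ell$ is attained, then so is $\ell-1$.

Let $K_Y$ be the divisor of $\Omega$ on $Y$. It is effective and $f$-exceptional. Put $B'=B+\frac c{n+1}K_Y$. For divisible $j$ we have
\[
H^0(Y,jB)\subset H^0(Y,jB')\subset H^0(X',jL).
\]
Fix $k$ for which \eqref{gain} and \eqref{att} hold. The sections of $kB$ generate $J^m(kB)$, whose determinant is $\cO_Y(NkB')$. So their Wronskians span a base-point-free subspace $U\subset H^0(Y,NkB')$. By \eqref{att}, \eqref{gain} and multilinearity, $U\subset\mathcal F_{\ell-2}(Nk)$.

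As $U$ is base-point-free, $\bigoplus_{j\geq0}H^0(Y,jNkB')$ is a finitely generated module over $\operatorname{Sym}U$. Choose finitely many admissible homogeneous generators. Then $H^0(Y,jNkB')$ lies in the span of admissible sections of height at most $(\ell-2)jNk+O(1)$, where the error does not depend on $j$. For large $j$ it is therefore contained in $\mathcal F_{\ell-1}(jNk)$. This proves the claim.

It follows that arbitrarily negative values of $\ell$ are attained, contradicting Lemma \ref{liou}. \qed

\section{From the diameter to line bundles}\label{sec:gh}

\paragraph{Outline of section}
We show that a Ricci-flat class of bounded diameter is comparable to an integral class. We first construct local potentials on a limit space, and then move the resulting cocycle back to the approximating manifolds.

\subsection{The limit space}

\begin{proposition}[A comparable line bundle]\label{line}
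Given $n$ and $d_0$, there is $C$ with the following property. Let $X$ be a Calabi--Yau $n$-fold, and let $\alpha$ be an ample class with $1\leq\alpha^n\leq2$ such that the Ricci-flat metric in $2\pi\alpha$ has diameter at most $d_0$. Then there is a line bundle $M$ with $C^{-1}\alpha\leq M\leq C\alpha$.
\end{proposition}

We use the following result.

\begin{theorem}[Dai--Liu \cite{DL}]\label{DL}
Let $(M_i,p_i)$ be complete K\"ahler $n$-folds with Ricci curvature uniformly bounded below and $\vol B(p_i,1)\geq v>0$. A subsequence converges in the pointed Gromov--Hausdorff sense to a normal complex space $Z$ of klt type, whose holomorphic functions are those that are locally uniform limits of holomorphic functions on the $M_i$.
\end{theorem}

In particular, $Z$ has rational singularities.

\subsubsection{Setup}
It suffices to prove Proposition \ref{line} along a subsequence of any given sequence $(X_i,\alpha_i)$. Let $\omega_i$ be the Ricci-flat metrics, and let $Z$ be their compact limit.

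By \cite{CC,CCT}, the regular set $R\subset Z$ is open, the convergence is smooth on $R$, and $S=Z\setminus R$ has Hausdorff dimension at most $2n-4$. So there are Lipschitz cutoffs $\chi_j\to1$, compactly supported in $R$, with $\|d\chi_j\|_{L^3}\to0$. The set $R$ lies in the smooth locus of $Z$. It carries a K\"ahler form $\omega$ and a holomorphic $n$-form $\Omega$ whose associated volume form is $\omega^n$. We normalize $d^c$ by $d^c\operatorname{Re}f=d\operatorname{Im}f$ for holomorphic $f$.

By the Cheng--Yau gradient estimate, holomorphic functions on $Z$ are locally Lipschitz. Hence, for any local embedding $w$ of $Z$,
\begin{equation}\label{lip}
dd^c|w|^2\leq C\omega
\end{equation}
after shrinking. Integration over $R$ thus makes $\omega$ a positive current on $Z$. The cutoffs $\chi_j$ show that it is closed.

\subsection{Local potentials}

\begin{lemma}[No Lelong numbers]\label{lelong}
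The current $\omega$ has Lelong number zero at every $z\in Z$.
\end{lemma}

\begin{proof}
There is an integer $A=A(n,v)$ with the following property. For every complete Ricci-flat K\"ahler $(M,p)$ with $\vol B(p,1)\geq v$, there are $s\in[1/A,1]$ and a holomorphic map $F\colon B(p,2s)\to\C^A$ such that
\[
F(p)=0,\qquad|F|\leq A,\qquad|F|\geq1\ \text{ on }\{s/2\leq d(p,\cdot)\leq s\}.
\]
Indeed, otherwise we could apply Theorem \ref{DL} to a sequence of counterexamples, and approximate a local embedding of the limit to get a contradiction.

Apply this to $(X_i,r^{-2}\omega_i)$ at points converging to $z$, and let $i\to\infty$. For each small $r$ we obtain a holomorphic map $F$ on $B(z,2sr)$ with $F(z)=0$. On $B(z,sr)$ it satisfies $|dF|\leq C/r$, and $\{|F|<1\}$ is relatively compact in that ball. Its zeros there form a compact analytic subset of a Stein neighborhood of $z$, so they are finite in number. The comparison theorem and the monotonicity of generalized Lelong numbers \cite[Ch.~III, \S\S5, 7]{Dem} give
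\[
\nu(\omega,z)\leq\nu(\omega,\log|F|)\leq C\int_{B(z,sr)}\omega\wedge(dd^c|F|^2)^{n-1}\leq Cr^2.
\]
Now let $r\to0$.
\end{proof}

\begin{lemma}[Continuous potentials]\label{pot}
Near each $z\in Z$ there is a continuous plurisubharmonic function $\varphi$ with $dd^c\varphi=\omega$ on $R$. Any two such functions differ locally by the real part of a holomorphic function.
\end{lemma}

\begin{proof}
Let $\pi\colon\tilde Z\to Z$ be a resolution that is an isomorphism over the smooth locus. Choose a finite map $G$ from a neighborhood of $z$ onto a ball in $\C^n$, with $G^{-1}(0)=\{z\}$. Write $G_*\omega=dd^c\psi$. By Lemma \ref{lelong} and the comparison theorem, $\psi$ has Lelong number zero at $0$. By \cite{Fav}, the function $\tilde\psi=\psi\circ G\circ\pi$ has Lelong number zero at every point of $\pi^{-1}(z)$.

Outside an analytic set we have $dd^c\tilde\psi\geq\pi^*\omega$. So $\pi^*\omega$ has finite mass, and its extension by zero is a closed positive current $T$, by the Skoda--El Mir theorem. The current $T'=dd^c\tilde\psi-T$ is also closed and positive.

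Both currents have zero Lelong numbers along $\pi^{-1}(z)$. Demailly's regularization \cite{Dem92}, applied near this compact fiber, shows that both have nonnegative degree on every curve in it. Their classes add up to zero, so these degrees vanish.

Since the singularities are rational, $H_2(\pi^{-1}(z),\Q)$ is spanned by curves \cite[(12.1.4)]{KM}. Hence $T$ is exact over a small Stein neighborhood of $z$. As $R^1\pi_*\cO=0$, we can write $T=dd^c\varphi$ there. The function $\varphi$ is plurisubharmonic and descends to $Z$.

We next prove continuity. The form $\Omega$ extends across $S$ in the smooth locus by the dimension bound, and then to $\tilde Z$ because it is square integrable. So $\omega^n$ is dominated by a smooth volume form on $\tilde Z$, and $\varphi\in L^6_{\rm loc}(\omega^n)$. On $R$, the Laplacian $\Delta\varphi$ is constant. Since $\|\varphi\,d\chi_j\|_{L^2}\to0$ locally, the Caccioppoli inequality shows that $\varphi\in W^{1,2}_{\rm loc}$ and that the equation holds weakly across $S$. The space $Z$ is doubling and satisfies a Poincar\'e inequality \cite{CC}, so Moser iteration shows that $\varphi$ is continuous.

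Finally, the difference of two potentials is bounded and pluriharmonic on $R$, so it is pluriharmonic on $\tilde Z$. The vanishing of $R^1\pi_*\cO$ implies that of $R^1\pi_*\R$. The difference is therefore the real part of a holomorphic function near each fiber, and this function descends to $Z$.
\end{proof}

\subsection{Proof of Proposition \ref{line}}

\subsubsection{A cocycle on the limit}
Take a finite cover of $Z$ by small open sets $U_a$, carrying the following data. Near $\overline U_a$ there are a potential $\varphi_a$ and a holomorphic embedding $w_a$. Near $\overline U_a\cap\overline U_b$ there is a holomorphic function $f_{ab}=-f_{ba}$ with $\varphi_a-\varphi_b=\operatorname{Re}f_{ab}$. By refining the cover, we arrange that $w_a$ and $f_{ab}$ are uniform limits of holomorphic maps $w_{a,i}$ and $f_{ab,i}=-f_{ba,i}$ on open subsets of $X_i$. The functions
\[
c_{abe}=\operatorname{Im}(f_{ab}+f_{be}+f_{ea})
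\]
are locally constant near the closed triple intersections, where they take finitely many values. They form a real \v Cech cocycle $c$.

We smooth the potentials by the gluing method of Richberg, as used in \cite{Var}. Choose $U'_a\Subset U_a$ that still cover $Z$. Choose smooth functions $0\leq\zeta_a\leq1$ of $w_a$, equal to $1$ on $U'_a$ and to $0$ near $\partial U_a$. By \eqref{lip}, $\varphi_a-\kappa|w_a|^2$ is plurisubharmonic for some $\kappa>0$. If the cover is fine enough, it extends to a plurisubharmonic function on the ambient space \cite{FN}. By convolution and Dini's theorem, it is then a uniform limit of smooth plurisubharmonic functions of $w_a$. So for small $\eta>0$ there are smooth strictly plurisubharmonic functions $\psi_a$ with
\[
|\psi_a(w_a)-\varphi_a-5\eta\zeta_a|<\eta\qquad\text{near }\overline U_a.
\]

\subsubsection{Returning to $X_i$}
Choose smooth partitions of unity $\rho_a$ on $X_i$, with uniformly bounded gradients, whose supports converge into compact subsets of the $U_a$. Near the support of $\rho_a$ define
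\[
u_a=\operatorname{max}_\eta\big\{\psi_b(w_{b,i})+\operatorname{Re}f_{ab,i}\big\}_b,
\]
where $\max_\eta$ is the regularized maximum \cite[Ch.~I, (5.18)]{Dem}. Near $\partial U_b$, the term with index $b$ is smaller than another term by at least $3\eta-o(1)$, so it does not contribute. Hence $u_a$ is smooth and plurisubharmonic for large $i$.

From now on, $o(1)$ denotes a form whose supremum norm for $\omega_i$ tends to zero. The gradient estimate gives $dd^cu_a\leq C\omega_i$. It also shows that $f_{ab,i}+f_{be,i}+f_{ea,i}-\sqrt{-1}c_{abe}$ tends to zero in $C^1$. Writing $h_{ab}=\operatorname{Im}f_{ab,i}$, we deduce that
\[
d^cu_a-d^cu_b=dh_{ab}+o(1).
\]
For large $i$, the cocycle $c$ defines a cocycle on $X_i$. Its \v Cech--de Rham form is the closed form
\[
\Theta_i(c)=\sum_{a,b,e}c_{abe}\,\rho_a\,d\rho_b\wedge d\rho_e=\sum_{a,b}h_{ab}\,d\rho_a\wedge d\rho_b+o(1).
\]
Using $\sum\rho_a=1$, we have $\sum_bd\rho_b\wedge d^cu_b=\sum_{a,b}\rho_a\,dh_{ab}\wedge d\rho_b+o(1)$. Therefore
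\begin{equation}\label{cech}
\Theta_i(c)+d\Big(\sum_a\rho_a\,d^cu_a-\sum_{a,b}\rho_ah_{ab}\,d\rho_b\Big)=\sum_a\rho_a\,dd^cu_a+o(1).
\end{equation}
The form $\sum\rho_a\,dd^cu_a$ lies between $0$ and $C\omega_i$. It is uniformly positive definite on a fixed ball in $R$. So the integral of its top power is bounded below.

\subsubsection{Rational approximation}
The cocycles that are constant on the level sets of the $c_{abe}$ form a finite-dimensional vector space defined over $\Q$. Given $\delta>0$, choose a rational cocycle $c'$ in this space such that $\Theta_i(c'-c)$ has norm much smaller than $\delta$, uniformly in $i$. Let $q$ be a common denominator of $c'$, and put $\xi_i=[\Theta_i(c')]$. Then $q\xi_i$ is integral. Since $H^2(X_i,\cO)=0$, it is the class of a line bundle.

By \eqref{cech}, for large $i$ the classes $\xi'_i=\xi_i+\delta\alpha_i$ and $C\alpha_i-\xi'_i$ have nonnegative degree on every curve, and $(\xi'_i)^n\geq C^{-1}$. Here $C$ is independent of $i$ and of small $\delta$. Siu's inequality \cite[Theorem 2.2.15]{Laz} gives $\xi'_i\geq2\kappa'\alpha_i$, with $\kappa'>0$ also independent of $i$ and $\delta$. Fixing $\delta\leq\kappa'$, we obtain $\kappa'\alpha_i\leq\xi_i\leq C\alpha_i$. The line bundles $M_i=q\xi_i$ prove the proposition. \qed

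\section{From line bundles to automorphisms}\label{sec:aut}

\paragraph{Outline of section}
We combine the preceding results with finiteness theorems for integral classes, and prove the statements in the introduction.

\subsection{Integral classes of bounded volume}
We use \cite[Theorems A and B]{Ser} in the version for klt Calabi--Yau pairs proved in that paper.

\begin{theorem}[Serebrennikov]\label{Ser}
Fix a Calabi--Yau manifold $X$ and a number $v$. Consider projective varieties $\bar X$ birational to $X$, with canonical singularities and trivial canonical class, together with the class of a very ample divisor $H$ with $H^n\leq v$. There are finitely many such pairs up to isomorphism.
\end{theorem}

\begin{lemma}[Moving a line bundle]\label{move}
For each $v$ there is an ample class $A$ on $X$ such that every big line bundle $M$ with $\vol(M)\leq v$ satisfies $g^*M\geq A$ for some $g\in\Bir(X)$.
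\end{lemma}

\begin{proof}
By \cite{BCHM}, $M$ has an ample model $f\colon X\dashrightarrow\bar X$. The variety $\bar X$ has canonical singularities and trivial canonical class. The divisor $\bar M=f_*M$ is an ample integral Weil divisor of volume at most $v$, and $M\geq f^*\bar M$.

By \cite[Corollaries 1.4 and 1.6]{Bir}, there is $E\in|m\bar M|$ with $m$ depending only on $n$, and the pairs $(\bar X,E_{\rm red})$ form a bounded family. So there is a very ample $H$ with $H^n$ and $H^{n-1}\cdot E_{\rm red}$ bounded. By Theorem \ref{Ser}, there are finitely many possibilities for $(\bar X,H)$. For each of them, the irregularity is zero and the degree of $E_{\rm red}$ is bounded, so $E_{\rm red}$ lies in finitely many linear equivalence classes.

These classes are big. Hence $E_{\rm red}-\kappa H$ is $\Q$-linearly equivalent to an effective divisor, for a uniform $\kappa>0$. It follows that $mM\geq\kappa f^*H$. The big classes $f^*H$ lie in finitely many $\Bir(X)$-orbits, which proves the lemma.
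\end{proof}

\subsection{Proofs of the theorems}

\subsubsection{Proof of Theorem \ref{bir}}
Let $\alpha$ be nef on a smooth minimal model $X'$, with $\alpha^n=1$ and $\hat\ve(\alpha)\geq\delta$. Choose a rational ample class $\alpha'$ on $X'$ with $\alpha\leq\alpha'\leq2\alpha$ and $(\alpha')^n\leq2$. Apply Theorem \ref{diam} to $\alpha'$ with a fixed rational $c<\delta$, and then apply Proposition \ref{line} to $X'_\sigma$. Conjugation preserves the lattice and the pseudoeffective cone, so we obtain a line bundle $M$ on $X$ with
\[
C^{-1}\alpha\leq M\leq C\alpha,\qquad C=C(X,\delta).
\]
By Lemma \ref{move}, there is an ample class $A$, depending only on $X$ and $\delta$, such that $g^*\alpha\geq A$ for some $g\in\Bir(X)$.

The class $g^*\alpha$ is movable. Monotonicity of positive intersection products \cite{BFJ} gives
\[
g^*\alpha\cdot A^{n-1}\leq\vol(g^*\alpha)=1.
\]
Thus $g^*\alpha$ lies in $\mathcal K=\{\xi\geq A:\xi\cdot A^{n-1}\leq1\}$, which is a compact subset of $\Bg(X)$.

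If $n=3$, every big class in $\Mov(X)$ is nef on a minimal model \cite{Kaw}, and all minimal models are smooth \cite{Kol}. This gives one direction of the last assertion. The other holds because $\hat\ve$ is positive, continuous and invariant. \qed

\subsubsection{Proof of Theorem \ref{main}}
Assume (ii). A compact subset of $\Bg(X)$ meets the nef cones of only finitely many marked minimal models \cite[Corollary 1.1.5]{BCHM}. So Theorem \ref{bir} provides a compact set $\mathcal K$ and $g_1,\dots,g_r\in\Bir(X)$ with the following property. For each $\alpha\in\mathcal S$ there are $g$ and $j$ with $g^*\alpha\in\mathcal K$ and $g^*\Amp(X)=g_j^*\Amp(X)$.

The birational map inducing $(g_j^*)^{-1}g^*$ is an isomorphism in codimension one and preserves the ample cone, so it is an automorphism. Hence, modulo $\Aut(X)$, the set $\mathcal S$ is contained in
\[
\Big\{\xi\in\bigcup_j(g_j^*)^{-1}\mathcal K\ :\ \xi\text{ nef},\ \ve(\xi)\geq\delta\Big\},\qquad\delta=\inf_{\mathcal S}\ve.
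\]
This set is compact. Its elements satisfy $\xi^{\dim V}\cdot V\geq\delta^{\dim V}$ for all subvarieties $V$, so they are ample by the criterion of Campana and Peternell \cite[Theorem 2.3.18]{Laz}. This proves (i).

Statement (i) implies (iii) because the Ricci-flat metric depends smoothly on its class. Finally assume (iii). Then the injectivity radius is bounded below, and there are holomorphic charts of uniform size in which the metrics are uniformly equivalent to the Euclidean one. Cutting off a small multiple of $\log|z|$ in such a chart gives a positive current in $\alpha$ with an isolated pole at the center, with Lelong number bounded below. Intersecting it with curves gives (ii). \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{models}]
Scale $\alpha$ to have volume one, and note that $\hat\ve(\alpha)\geq\ve(\alpha)$. By Theorem \ref{bir}, after a change of marking the nef cone of the model meets a fixed compact subset of $\Bg(X)$. Only finitely many marked minimal models have this property.
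\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
The group $\Bir(X)$ acts by matrices of determinant $\pm1$. So $\vol/\lambda^{n/\rho}$ is a positive continuous function on $\Bg(X)$, invariant under $\Bir(X)$ and under scaling. Apply Theorem \ref{bir}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
Each class $D+sA$ is nef on a smooth minimal model. After scaling to volume one, these classes leave every compact subset of $\Bg(X)$ as $s\downarrow0$. If \eqref{rec} holds, Theorem \ref{bir} therefore shows that $\Bir(X)$ has infinite image.

Conversely, suppose the image is infinite. Then it contains an element that multiplies the two boundary rays of the pseudoeffective cone by $\theta$ and $\theta^{-1}$, for some $\theta>1$. The powers of this element act cocompactly on the projectivized big cone, which gives \eqref{rec}. Let $x,y$ be coordinates along the two rays. Then $\vol/(xy)^{n/2}$ is invariant under this element and under scaling, so it is bounded above and below. Along $D+sA$, the product $xy$ is comparable to $s$.
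\end{proof}

\end{document}
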